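# A dimension dichotomy for the distributed compression of two Gaussian vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two correlated Gaussian vectors are compressed by separate encoders and reproduced under two mean-square error constraints. For scalar sources, Wagner, Tavildar and Viswanath proved that Gaussian quantization followed by binning is optimal. We determine exactly the dimensions for which this theorem holds. If one source is scalar, it holds for the whole rate region, whatever the dimension of the other. If both dimensions are at least two, it fails, even for the sum rate. In that case no fixed multi-letter Berger–Tung bound is tight for all sources, even with arbitrary non-Gaussian auxiliary variables.

## 1. Introduction

Charalambous and van Schuppen [2] study lossy network compression of a pair of correlated Gaussian vectors under two mean-square error constraints. Their main tool is the family of Gaussian variables $W$ that make the two vectors conditionally independent. They treat the Gray–Wyner network, where one encoder sees both vectors (see [12, 13] for later work), and they ask for applications to other multi-user problems. We consider the same sources and distortions when the two vectors are encoded separately.

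### The problem

Let $Y=(Y_1,Y_2)\in\mathbb R^{p_1}\times\mathbb R^{p_2}$ be centered Gaussian with covariance $\Sigma\succ0$, and let $Y^n$ consist of $n$ independent copies. Encoder $i$ maps $Y_i^n$ to one of at most $e^{nR_i}$ messages. From both messages a decoder forms estimates with $\mathbb E|Y_i^n-\hat Y_i^n|^2\le n\Delta_i$. The *rate region* $\mathcal R$ is the closure of the set of all tuples $(R_1,R_2,\Delta_1,\Delta_2)$ obtained in this way. Information is measured in nats.

An *$n$-letter test channel* is a pair $U=(U_1,U_2)$ such that $U_1-Y_1^n-Y_2^n-U_2$ is a Markov chain. By the Berger–Tung theorem [1], $\mathcal R$ contains every tuple with

$$
\begin{gathered}
nR_1\ge I(Y_1^n;U_1|U_2),\quad nR_2\ge I(Y_2^n;U_2|U_1),\quad n(R_1+R_2)\ge I(Y^n;U),\\
n\Delta_i\ge \mathbb E\big|Y_i^n-\mathbb E[Y_i^n|U]\big|^2\quad(i=1,2).
\end{gathered}\tag{1}
$$

Let $\mathcal B_m$ be the closed convex hull of these tuples over all test channels with $n\le m$. Let $\mathcal G$ be the closed convex hull of those obtained from the one-letter *Gaussian test channels*

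$$V_i=\Lambda_i^{1/2}Y_i+\text{independent standard Gaussian noise},\qquad \Lambda_i\succeq0. \tag{2}$$

Thus $\mathcal G\subseteq\mathcal B_1\subseteq\mathcal B_2\subseteq\dots\subseteq\mathcal R$. The basic question is whether $\mathcal R=\mathcal G$.

### Previous results

- For $p_1=p_2=1$ the answer is yes. This is due to Wagner, Tavildar and Viswanath [15], building on Oohama [7]. Wang, Chen and Wu [18] gave another proof for the sum rate.
- If only one source has a distortion constraint, the answer is yes in all dimensions (Rahman and Wagner [9, 10]).
- With both constraints, the known outer bounds meet $\mathcal G$ under additional hypotheses. See [9] for the scalar–vector case, and Oohama [8]. Wang and Chen [16, 17] proved tightness for vectors at high resolution and under weak dependence.
- Berger–Tung coding is known to be suboptimal in other problems: for reconstructing a function of both sources [4, 5], and for certain discrete sources with common or nearly common components [11, 14].

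To my knowledge, the question with both constraints was open for every $(p_1,p_2)\ne(1,1)$.

### New results

**Theorem 1.**

**(a)** If $\min(p_1,p_2)=1$, then $\mathcal R=\mathcal G$ for every $\Sigma\succ0$.

**(b)** If $\min(p_1,p_2)\ge2$, then for every $m\ge1$ there are $\Sigma\succ0$ and distortions $(\Delta_1,\Delta_2)$ at which the minimum sum rate in $\mathcal R$ is strictly smaller than the minimum sum rate in $\mathcal B_m$. In particular $\mathcal R\neq\mathcal G$.

Part (b) comes from an explicit family of sources. Let $C,G,N$ be independent centered Gaussian scalars with variances $2,\frac12,1$. For small $\gamma,\varepsilon>0$ put

$$
\begin{gathered}
X_1=G+\gamma N,\qquad X_2=G-\gamma N,\\
Y_1=(C+X_1,\ \varepsilon X_1,\ \varepsilon Z_1),\qquad Y_2=(C-X_2,\ \varepsilon(X_2+\varepsilon Z_0),\ \varepsilon Z_2).
\end{gathered}\tag{3}
$$

Here $Z_0\in\mathbb R$ and $Z_i\in\mathbb R^{p_i-2}$ are further independent standard Gaussians. The covariance of $Y$ is nonsingular. Define

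$$
\mathcal L=2(R_1+R_2)+\tfrac12(\Delta_1+\Delta_2),\qquad \mathcal L_0=\ln2+\tfrac32+\gamma^2,\qquad \ell=\ln(1/\gamma).
$$

As $\varepsilon\to0$, the value $\mathcal L_0$ is the cost of describing only $C$, at distortion $1$.

**Theorem 2.** For all sufficiently small $\gamma$, and then all sufficiently small $\varepsilon$, the source (3) satisfies

$$\inf_{\mathcal B_d}\mathcal L\le \mathcal L_0-\frac{\gamma^2}{2000\,\ell^2}\qquad\text{for } d=\lceil10^4\ell^3/\gamma^2\rceil, \tag{4}$$

$$\inf_{\mathcal B_m}\mathcal L\ge \mathcal L_0-1100\,\gamma^4\ell\qquad\text{for all } m\le 10^{-4}/(\gamma^2\ell). \tag{5}$$

For fixed $m$ and small $\gamma$, the right side of (4) is smaller than that of (5). This gives Theorem 1(b). The two bounds also determine the number of letters needed for the improvement, namely $\gamma^{-2}$ up to logarithmic factors. The gap we obtain is numerically small, and we do not give a formula for $\mathcal R$ when both dimensions are at least two.

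Sections 2 and 3 prove (4) and (5). Section 4 proves Theorem 1(a). Section 5 shows, by a much simpler argument, that the scalar sum-rate theorem also fails for many encoders.

We repeatedly use the following consequence of the Gaussian rate–distortion bound. If $Z\sim\mathcal N(0,vI_n)$ and $U$ is arbitrary, then

$$\mathbb E\big|\mathbb E[Z|U]\big|^2\le 2v\,I(Z;U). \tag{6}$$

Indeed, if the left side equals $nvx$, then $I(Z;U)\ge-\frac n2\ln(1-x)\ge nx/2$.

## 2. The code: proof of (4)

The first coordinates of $Y_1$ and $Y_2$ are $C+\gamma N+G$ and $C+\gamma N-G$. So the decoder mainly wants $C+\gamma N$. Both encoders essentially know $C$, but neither knows much about $N$.

We let both encoders compute two equally good codewords for a block of $C$. We then arrange, without communication between them, that the decoder tends to receive the codeword that is better aligned with $N$. On a block of length $d$ this gains about $\gamma\sqrt{d/\ln d}$ and costs only $O(\ln d)$. A codeword sent by both encoders is paid for once, because the sum rate is a joint entropy.

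In this section $C,G,N,X_i$ denote blocks of length $d$. Until Step 5 we assume that encoder $i$ observes $(C,X_i)$, and we count distortion only in the first coordinate of each $Y_i$.

**Step 1: two codewords.** Consider the channel $\hat C\,|\,C\sim\mathcal N(C/2,I/2)$. It has $I(C;\hat C)=\frac d2\ln2$ and $\mathbb E|C-\hat C|^2=d$.

The strong functional representation lemma of Li and El Gamal [6] says that the output of a channel with mutual information $I$ bits can be written as a function of the input and an independent random seed, with conditional entropy given the seed at most $I+\log_2(I+1)+4$ bits.

Apply it with two independent seeds $Q_0,Q_1$, independent of the sources. We get $\hat C_0,\hat C_1$, conditionally i.i.d. given $C$, with

$$H(\hat C_j|Q_j)\le h_d:=\tfrac d2\ln2+\ln(d/2+1)+4\ln2 .$$

The difference $\hat C_1-\hat C_0$ has law $\mathcal N(0,I_d)$. Put

$$\theta=\frac{\hat C_1-\hat C_0}{|\hat C_1-\hat C_0|},\qquad \xi=\theta\cdot N.$$

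By symmetry between the two codewords,

$$\mathbb E[\theta\cdot\hat C_1]=-\mathbb E[\theta\cdot\hat C_0]=\tfrac12\mathbb E|\hat C_1-\hat C_0|=(\tfrac12+o(1))\sqrt d. \tag{7}$$

**Step 2: the messages.** Let $T$ be an independent uniform variable on $[0,3)$. For now $Q=(Q_0,Q_1,T)$ is known to all parties. With $L=\sqrt{8\ln d}$, the encoders compute

$$a=\Big\lfloor\frac{\theta\cdot X_1}{2\gamma L}+T\Big\rfloor \bmod 3,\qquad b=\Big\lfloor\frac{\theta\cdot X_2}{2\gamma L}+T+\frac12\Big\rfloor\bmod3 .$$

The message $U_1$ consists of $a$ and an attachment. The message $U_2$ consists of $b$ and an attachment. The attachments are:

| value of $a$ or $b$ | 0 | 1 | 2 |
|---|---|---|---|
| encoder 1 attaches | $\hat C_0$ | $\hat C_1$ | nothing |
| encoder 2 attaches | $\hat C_0$ | nothing | $\hat C_1$ |

Call $(a,b)$ *good* if $b-a\in\{0,1\}$ modulo 3. For a good pair the messages contain exactly one codeword $\hat C_J$, possibly twice. Its index is:

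| | $a=0$ | $a=1$ | $a=2$ |
|---|---|---|---|
| $b=a$ | $J=0$ | $J=1$ | $J=1$ |
| $b=a+1$ | $J=0$ | $J=1$ | $J=0$ |

The decoder estimates both first coordinates by $\hat Y=\hat C_J$ for a good pair, and by $\hat Y=0$ otherwise. Put $\chi=2J-1$ for a good pair and $\chi=0$ otherwise.

Since $G$ and $N$ are isotropic, $(\theta\cdot G,\xi,T)$ is independent of $(C,Q_0,Q_1)$, and $\xi$ is standard normal. Hence

$$(a,b,\xi,T)\ \text{ is independent of }\ (C,Q_0,Q_1). \tag{8}$$

The arguments of the two floors differ by $\frac12-\xi/L$. So the pair is good whenever $|\xi|<L/2$, and

$$\Pr(\text{not good})\le e^{-L^2/8}=1/d.$$

Fix $\xi$ with $|\xi|<L/2$ and average over $T$. The event $b=a$ has probability $\frac12+\xi/L$, and $a$ is uniform and independent of this event. The second table gives

$$\mathbb E[\chi|\xi]=\tfrac13\big(\tfrac12+\tfrac\xi L\big)-\tfrac13\big(\tfrac12-\tfrac\xi L\big)=\frac{2\xi}{3L}.$$

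Since $\mathbb E[|\xi|;\,|\xi|\ge L/2]\le1/d$, it follows that

$$\mathbb E[\xi\chi]=(1+o(1))\frac2{3L}. \tag{9}$$

**Step 3: rate.** By (8), conditioning on $(a,b,T)$ does not change the law of $(\hat C_j,Q_j)$. Good pairs carry one codeword and other pairs at most two. Therefore

$$2H(U_1,U_2|Q)\le2\ln9+2(1+1/d)h_d=d\ln2+2\ln d+O(1).$$

**Step 4: distortion.** The average of the two squared errors is

$$\mathbb E|C+\gamma N-\hat Y|^2+\mathbb E|G|^2=\mathbb E|C-\hat Y|^2+\gamma^2d+\tfrac d2-2\gamma\,\mathbb E[N\cdot\hat Y].$$

By (8), $\mathbb E|C-\hat Y|^2=d+d\Pr(\text{not good})\le d+1$.

The vector $N-\xi\theta$ has mean zero given $(C,Q,\theta\cdot G,\xi)$, and these variables determine $\hat Y$. So (7), (8) and (9) give, for large $d$,

$$\mathbb E[N\cdot\hat Y]=\mathbb E[\xi\,\theta\cdot\hat Y]=\mathbb E[\xi\chi]\;\mathbb E[\theta\cdot\hat C_1]=(1+o(1))\frac{\sqrt d}{3L}\ge\frac19\sqrt{\frac d{\ln d}}.$$

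Given $Q$, the messages are deterministic functions of the observations, so the sum rate in (1) is their joint entropy divided by $d$. The cost averaged over $Q$ is thus at most

$$\mathcal L_0+\frac{3\ln d}d-\frac{2\gamma}{9\sqrt{d\ln d}}.$$

For $d=\lceil10^4\ell^3/\gamma^2\rceil$ we have $\ln d=(2+o(1))\ell$ as $\gamma\to0$. The bound becomes

$$\mathcal L_0-\Big(\frac{\sqrt2}{900}-\frac6{10^4}+o(1)\Big)\frac{\gamma^2}{\ell^2}\le\mathcal L_0-\frac{9}{10^4}\frac{\gamma^2}{\ell^2}. \tag{10}$$

**Step 5: the actual source.** Fix a value of $Q$ whose cost is at most the average. The messages then take countably many values. For each message, merge all but finitely many values into one. This does not increase the joint entropy. By martingale convergence, it increases the minimum mean-square errors by as little as we wish. We now have finite-valued encoders and a bounded decoder.

For the source (3), encoder 1 recovers $(C,X_1)$ exactly. Encoder 2 recovers $(C+\varepsilon Z_0,X_2+\varepsilon Z_0)$ and applies its map to that pair. The block $(C,X_2)$ has a density and translation is continuous in $L^1$. So the probability that the message changes tends to zero with $\varepsilon$.

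The joint entropy and the errors in the first coordinates therefore converge as $\varepsilon\to0$. Estimating all other coordinates by zero costs $O(\varepsilon^2)$. The slack between (10) and (4) absorbs these losses. ∎

## 3. Short test channels: proof of (5)

Let $U=(U_1,U_2)$ be any $n$-letter test channel with $n\le10^{-4}/(\gamma^2\ell)$ and finite sum rate. Since $\mathcal L$ is linear, it suffices to prove the bound for the tuples (1). In this section $C,G,N,X_i$ are blocks of length $n$.

Each of $Z_0,Z_1,Z_2$ enters only one source. So, given $(C,G,N)$, the variables $U_1,U_2$ are independent, and the conditional law $P_i$ of $U_i$ depends only on $(C,X_i)$. Also $I(Y^n;U)\ge I(C,G,N;U)$.

Write $g(U)=\mathbb E[C|U]$, $\hat G=\mathbb E[G|U]$, $\hat N=\mathbb E[N|U]$, and

$$k=I(G,N;U|C).$$

Keep only the distortion of the first coordinates and expand the squares. This gives

$$
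\begin{aligned}
n\mathcal L\ge{}&\big[2I(C;U)+\mathbb E|C-g|^2\big]+\big[2k-\mathbb E|\hat G|^2-\gamma^2\mathbb E|\hat N|^2\big]\\
&+n(\tfrac12+\gamma^2)-2\gamma\,\mathbb E[N\cdot g].
\end{aligned}
$$

The first bracket is at least $n\min_{x>0}(\ln(2/x)+x)=n(\ln2+1)$. Since $C$ is independent of $(G,N)$, we have $k\ge I(G,N;U)$. So (6), applied to $(\sqrt2G,N)$, gives $2\mathbb E|\hat G|^2+\mathbb E|\hat N|^2\le2k$. The second bracket is therefore at least $k$, and

$$n(\mathcal L-\mathcal L_0)\ge k-2\gamma\,\mathbb E[N\cdot g]. \tag{11}$$

A direct use of (6) bounds $\mathbb E[N\cdot g]$ only by a multiple of $\sqrt{nk}$. The next lemma improves this by using the fact that the two messages are produced separately.

**Lemma 3.** Let $\ell\ge1$, $\beta=\sqrt{2n}+\sqrt{8\ell}$ and $\tau=\sqrt{6\ell}$. Then

$$\mathbb E[N\cdot g]\le5\beta\gamma\sqrt k+4\beta\tau k+4\beta\gamma^3 .$$

*Proof.* Fix a measurable version of $g$ defined at all pairs $(u_1,u_2)$. Let $g_0$ be its projection onto the centered ball of radius $\beta$.

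*Truncation.* Gaussian concentration gives $\Pr(|C|>\sqrt{2n}+u)\le e^{-u^2/4}$. By Jensen's inequality,

$$\mathbb E|g-g_0|^2=\mathbb E(|g|-\beta)_+^2\le\mathbb E(|C|-\beta)_+^2\le e^{-2\ell}\int_0^\infty2se^{-s^2/4}ds=4\gamma^2 .$$

Hence

$$\mathbb E[N\cdot(g-g_0)]=\mathbb E[\hat N\cdot(g-g_0)]\le2\gamma\sqrt{2k}\le\beta\gamma\sqrt k. \tag{12}$$

*Decomposition.* Let $\bar P_i$ be the law of $U_i$ given $C$ alone. Draw $U_i'\sim\bar P_i$ independently of everything else given $C$. We evaluate $\mathbb E[N\cdot g_0]$ using

$$P_1\otimes P_2=P_1\otimes\bar P_2+\bar P_1\otimes P_2-\bar P_1\otimes\bar P_2+(P_1-\bar P_1)\otimes(P_2-\bar P_2).$$

The third term contributes zero, since $N$ is independent of $(U_1',U_2')$.

*The first two terms.* Put $v=\frac12+\gamma^2$. We have the Markov chain $N-X_1-(U_1,U_2')$ and $\mathbb E[N|X_1]=\gamma X_1/v$. Also $I(X_1;U_1,U_2')\le I(X_1;U_1|C)\le k$. By (6),

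$$\mathbb E[N\cdot g_0(U_1,U_2')]=\frac\gamma v\,\mathbb E[X_1\cdot g_0(U_1,U_2')]\le\frac\gamma v\,\beta\sqrt{2vk}\le2\beta\gamma\sqrt k. \tag{13}$$

The second term satisfies the same bound.

*The last term.* Let $\hat g=g/|g|$, taken to be a fixed unit vector where $g=0$. Put $F=(|N\cdot\hat g|-\tau)_+$, so that $|N\cdot g_0|\le\beta(\tau+F)$. The last term contributes at most

$$\beta\tau\,\mathbb E\big[\|P_1-\bar P_1\|_1\|P_2-\bar P_2\|_1\big]+\beta\,\mathbb E\iint F\,d(P_1+\bar P_1)\,d(P_2+\bar P_2).$$

Pinsker's inequality gives $\mathbb E\|P_i-\bar P_i\|_1^2\le2I(X_i;U_i|C)\le2k$. So the first expectation is at most $2k$.

The second expectation is the sum of $\mathbb EF$ over the four pairs $(U_1,U_2)$, $(U_1,U_2')$, $(U_1',U_2)$, $(U_1',U_2')$. Each pair has mutual information at most $k$ with $N$. Under the product of the law of $N$ and the law of the pair, $N\cdot\hat g$ is a standard normal variable $\xi$. The Donsker–Varadhan inequality therefore gives, for each pair,

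$$\mathbb EF\le k+\ln\mathbb Ee^{(|\xi|-\tau)_+}\le k+\int_0^\infty e^se^{-(\tau+s)^2/2}ds\le k+e^{-\tau^2/2}=k+\gamma^3 .$$

Here we used $\tau\ge2$. So the last term contributes at most $\beta(2\tau k+4k+4\gamma^3)\le4\beta\tau k+4\beta\gamma^3$. Adding (12) and twice (13) proves the lemma. ∎

We have $\beta^2\le4n+16\ell\le20n\ell$. By the assumption on $n$, for small $\gamma$,

$$(16\gamma\beta\tau)^2\le6144\,\gamma^2\ell n+24576\,\gamma^2\ell^2\le1 .$$

Now (11) and Lemma 3 yield

$$n(\mathcal L-\mathcal L_0)\ge\frac k2-10\beta\gamma^2\sqrt k-8\beta\gamma^4\ge-50\beta^2\gamma^4-8\beta\gamma^4\ge-53\beta^2\gamma^4\ge-1060\,n\gamma^4\ell .$$

This proves (5), and with it Theorem 2 and Theorem 1(b). ∎

## 4. One scalar source: proof of Theorem 1(a)

Let $p_1=1$. Independent sources give two classical point-to-point problems, so assume that $Y_1$ and $Y_2$ are dependent. Write $\langle A,A'\rangle=\operatorname{tr}(AA')$.

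### 4.1 The best Gaussian test channel

Fix weights $\mu_1,\mu_2,b>0$ and a matrix $B\succ0$. Put

$$\mathbf B=\operatorname{diag}(b,B),\qquad \mu=\max(\mu_1,\mu_2),\qquad \nu_i=\mu-\mu_i.$$

For an $n$-letter test channel $U$, let $\tilde K$ be the error covariance of the conditional mean of $Y$ given $U$, averaged over the $n$ letters. Define

$$\Phi(U)=\frac2n\Big[\mu I(Y^n;U)-\sum_i\nu_iI(Y_i^n;U_i)\Big]+\langle\mathbf B,\tilde K\rangle .$$

The first term is the minimum of $2\mu_1R_1+2\mu_2R_2$ subject to the rate constraints in (1). In particular, it is nondecreasing in $\mu_1$.

For a Gaussian test channel $V$ as in (2), put

$$\Lambda=\operatorname{diag}(\Lambda_1,\Lambda_2),\qquad K=\operatorname{Cov}(Y|V)=(\Sigma^{-1}+\Lambda)^{-1},\qquad P_i=\operatorname{Cov}(Y_i|V_i).$$

Then

$$\Phi(V)=\mu\ln\det(I+\Sigma\Lambda)-\sum_i\nu_i\ln\det(I+\Sigma_{ii}\Lambda_i)+\langle\mathbf B,K\rangle .$$

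This is at least $\min(\mu_1,\mu_2)\ln\det(I+\Sigma\Lambda)$, so a minimizer $V$ exists. Fix one. We shall prove that the messages $U$ of every code satisfy

$$\Phi(U)\ge\Phi(V). \tag{14}$$

This implies the theorem. Every code satisfies (1) with $U$ its messages, and $\Phi(V)$ is the weighted cost of a point of $\mathcal G$ when $B$ is a multiple of $I$. The set $\mathcal G\subset\mathbb R_+^4$ is closed, convex and upward closed. So any point outside it is strictly separated from it by a linear functional with positive coefficients, which (14) rules out for codes.

The first-order conditions at $V$ are

$$M_i:=\mu K_{ii}-\nu_iP_i-(K\mathbf BK)_{ii}\succeq0,\qquad M_i\Lambda_i=0 . \tag{15}$$

From now on we use only (15).

**We may assume $M_1=0$.** Otherwise $\Lambda_1=0$, since both are scalars. Then $P_2=K_{22}$, and neither $M_2$ nor $\Phi(V)$ depends on $\mu_1$. The number $M_1$ is continuous in $\mu_1$. At $\mu_1=0$ it equals $\mu_2(K_{11}-P_1)-(K\mathbf BK)_{11}<0$. So we can decrease $\mu_1$ to a positive value at which $M_1=0$. This does not increase $\Phi(U)$, so it suffices to prove (14) for the new weight.

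**Normalization.** Scale the weights so that $\mu=1$. Change coordinates in each $Y_i$, adjusting $b$ and $B$, so that

$$K=\begin{pmatrix}1&r^T\\ r&I\end{pmatrix},\qquad z=|r|^2\in(0,1),\qquad q=1-z .$$

Here $r\ne0$ because $K^{-1}$ and $\Sigma^{-1}$ have the same off-diagonal block. Put

$$M=M_2,\qquad\sigma=r^TMr,\qquad S=K-K\mathbf BK,\qquad S^\circ=S-\operatorname{diag}(0,M).$$

By (15), the diagonal blocks of $S^\circ$ are $\nu_iP_i$. Direct multiplication gives

$$S_{11}=1-b-r^TBr,\qquad S_{21}=(1-b)r-Br,\qquad S_{22}=I-B-brr^T\preceq I.$$

Consequently

$$S_{21}=S_{22}r-bqr,\qquad r^TS_{22}r=S_{11}-q+bq(1+z). \tag{16}$$

### 4.2 A family of lower bounds

Let $t\in(0,1)$ be a parameter, chosen later. Set $\tau=1-tq\in(z,1)$, $w=(\sqrt\tau,\ r/\sqrt\tau)$, and

$$D=K-ww^T=\operatorname{diag}(D_1,D_2),\qquad D_1=tq,\quad D_2=I-rr^T/\tau .$$

We evaluate quadratic forms at vectors $x=(a,\ v+sr/z)$ with $a,s\in\mathbb R$ and $v\perp r$. Since $1-z/\tau=(1-t)q/\tau$,

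$$x^TDx\ge tqa^2+|v|^2+(1-t)qs^2/z . \tag{17}$$

In particular $D\succ0$, and $D^{-1}-K^{-1}=gg^T$ for some vector $g$.

Let $W=g^TY+\zeta$, where $\zeta$ is independent standard normal, and generate $W^n$ letter by letter. Then $\operatorname{Cov}(Y|W,V)=D$. Also $\operatorname{Cov}(Y|W)^{-1}=D^{-1}-\Lambda$ is block diagonal. So $W$ makes $Y_1$ and $Y_2$ conditionally independent.

Let $\tilde D$ be the averaged error covariance of $Y$ given $(W^n,U)$. By conditional independence it is block diagonal. Its block $\tilde D_i$ is the averaged error covariance of $Y_i$ given $(W^n,U_i)$. Define

$$A=K^{-1}(\tilde K-K)K^{-1},\qquad \Omega=D^{-1}(\tilde D-D)D^{-1}=\operatorname{diag}(\Omega_1,\Omega_2),\qquad E=A-\Omega .$$

The prefix $\delta$ compares an information quantity for the code with its Gaussian counterpart. For example,

$$\delta h(W|U_1)=\tfrac2nh(W^n|U_1)-2h(W|V_1).$$

The next lemma collects tangent forms of known estimates. Part (i) follows Wang, Chen and Wu [18]. The Fisher information argument in (iv) follows [3, 16].

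**Lemma 4.**

(i) $E\succeq0$.

(ii) $\langle A_{22},M\rangle\le0$.

(iii) $\delta h(W|U)\le\langle A,K-D\rangle$ and $\delta h(Y_i|W,U_i)\le\langle\Omega_i,D_i\rangle$.

(iv) $e_i:=\delta h(W|U_i)-\langle\Omega_i,P_i-D_i\rangle\ge0$.

*Proof.* (i) Let $\hat Y$ be the conditional mean given $U$. At each letter, estimate $Y$ by $DK^{-1}\hat Y+DgW$. The error is $DK^{-1}(Y-\hat Y)-Dg\zeta$. Hence

$$\tilde D\preceq DK^{-1}\tilde KK^{-1}D+Dgg^TD=D+DAD.$$

(ii) Since $\tilde K\preceq\Sigma$, we have $A\preceq K^{-1}\Sigma K^{-1}-K^{-1}=\Lambda+\Lambda\Sigma\Lambda$. Now use $M\succeq0$ and $M\Lambda_2=0$.

(iii) By the Gaussian maximum entropy bound and concavity of the logarithm,

$$\delta h(W|U)\le\ln\frac{1+g^T\tilde Kg}{1+g^TKg}\le\frac{g^TKAKg}{1+g^TKg}=\langle A,K-D\rangle .$$

Likewise $\delta h(Y_i|W,U_i)\le\ln\det(D_i^{-1}\tilde D_i)\le\langle\Omega_i,D_i\rangle$.

(iv) Write $W=c^TY_i+\zeta'$, with $\zeta'$ independent of $Y_i$ and of variance $\rho>0$. By the identity between Fisher information and mean-square error, the per-letter Fisher information of $W^n$ given $U_i$ is

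$$\tilde J=\rho^{-1}-\rho^{-2}c^T\tilde D_ic.$$

Its Gaussian counterpart is $J=\rho^{-1}-\rho^{-2}c^TD_ic=(c^TP_ic+\rho)^{-1}$. Stam's inequality and Jensen's inequality give $\frac2nh(W^n|U_i)\ge\ln(2\pi e/\tilde J)$. Thus

$$\delta h(W|U_i)\ge1-\tilde J/J=\frac{c^TD_i\Omega_iD_ic}{\rho^2J}=\langle\Omega_i,P_i-D_i\rangle .$$

The last step uses $P_i-D_i=JP_icc^TP_i$ and $D_ic=\rho JP_ic$. ∎

Conditional independence gives

$$
\begin{aligned}
I(Y^n;U)&=I(W^n;U)+\sum_iI(Y_i^n;U_i|W^n),\\
I(Y_i^n;U_i)&=I(W^n;U_i)+I(Y_i^n;U_i|W^n).
\end{aligned}\tag{18}
$$

Also $\langle\mathbf B,\tilde K-K\rangle=\langle A,K-S\rangle$. Therefore, by Lemma 4(iii) and (iv),

$$
\begin{aligned}
\Phi(U)-\Phi(V)&=-\delta h(W|U)+\sum_i\big[\nu_i\,\delta h(W|U_i)-(1-\nu_i)\,\delta h(Y_i|W,U_i)\big]+\langle A,K-S\rangle\\
&\ge\langle A,D-S\rangle+\sum_i\langle\Omega_i,\nu_iP_i-D_i\rangle+\sum_i\nu_ie_i .
\end{aligned}
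$$

Using Lemma 4(ii) and $S^\circ_{ii}=\nu_iP_i$, we obtain

$$\Phi(U)-\Phi(V)\ge\langle E,D-S^\circ\rangle+\sum_i\nu_ie_i . \tag{19}$$

It remains to choose $t$. At least one of $\nu_1,\nu_2$ is zero.

### 4.3 The case $\nu_1=0$, $\nu_2=\nu\in[0,1)$

We find $t$ with $D\succeq S^\circ$. Then (19) gives (14).

The matrix $\operatorname{Cov}(Y|V_2)$ is the inverse of $K^{-1}-\operatorname{diag}(\Lambda_1,0)$. By the Sherman–Morrison formula, $P_2$ equals $I$ plus a nonnegative multiple of $rr^T$. So $\nu P_2$ acts as $\nu$ on $r^\perp$, and $\nu P_2r=kqr$ for some $k\ge0$. Moreover $M=S_{22}-\nu P_2\preceq(1-\nu)I$, which gives

$$|Mr|^2\le(1-\nu)\sigma .$$

Since $S_{11}=0$, we have $u:=1-b=r^TBr>0$. Choose $t=b-k$. Then (16) reads

$$S_{21}=Mr-tqr,\qquad \sigma=q(tz-u).$$

Hence $0<u/z\le t\le b<1$, so this choice is admissible. We compute

$$x^TS^\circ x=2a\,v^TMr-2(uq/z)as+\nu|v|^2+kqs^2/z .$$

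Subtract this from (17), using $tq=(\sigma+uq)/z$ and $1-t-k=u$:

$$x^T(D-S^\circ)x\ge\Big[\frac\sigma za^2-2a\,v^TMr+(1-\nu)|v|^2\Big]+\frac{uq}z(s+a)^2 .$$

The bracket is nonnegative because $|Mr|^2\le(1-\nu)\sigma$ and $z<1$. This proves (14) in this case.

### 4.4 The case $\nu_2=0$, $\nu_1=\nu\in(0,1)$

Here we combine (19) with a second bound, in the spirit of the one-helper converses [7, 9].

Now $M=S_{22}\preceq I$, so $|Mr|^2\le\sigma$. Also $1-b>S_{11}=\nu P_1\ge\nu$, so $b<1-\nu$. Define

$$D'=\begin{pmatrix}q+\sigma&r^TM\\ Mr&M\end{pmatrix},\qquad H=D'-S=bq\begin{pmatrix}1+z&r^T\\ r&0\end{pmatrix}.$$

The formula for $H$ follows from (16). Put $f=e_1/(P_1-D_1)\ge0$, so that

$$\eta:=\delta h(W|U_1)=(\Omega_1+f)(P_1-D_1).$$

**Lemma 5.** $\ \Phi(U)-\Phi(V)\ge\langle E,H\rangle+f\big((1-\nu)tq-bq(1+z)\big)$.

*Proof.* Let $Z=(I-M)^{1/2}Y_2+M^{1/2}\zeta''$, where $\zeta''$ is independent standard Gaussian. Then $\operatorname{Cov}(Z|V)=I$ and $\operatorname{Cov}(Y|Z,V)=D'$.

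Since $M\Lambda_2=0$, we have $\Lambda_2^{1/2}Z=\Lambda_2^{1/2}Y_2$. So $V_2$ is a function of $Z$ plus independent noise. This gives

$$I(Y_2;V_2|V_1)=I(Z;V_2|V_1),\qquad \operatorname{Var}(Y_1|Z,V_1)=q+\sigma .$$

For the code, data processing gives $I(Y_2^n;U_2|U_1)\ge I(Z^n;U_2|U_1)$. Hence

$$\delta I(Y_2;U_2|U_1)\ge\delta h(Z|U_1)-\delta h(Z|U). \tag{20}$$

The maximum entropy bound gives

$$\delta h(Z|U)\le\langle I-M,\tilde K_{22}-I\rangle=\langle A,K-D'\rangle . \tag{21}$$

Next, $Y_1-W-Z$ is a Gaussian Markov chain, $W$ is scalar, and $\operatorname{Cov}(Z|W)\succ0$. After an invertible linear map, $Z$ is therefore $(cW,0,\dots,0)$ plus standard Gaussian noise independent of $(Y_1,W)$. Let

$$\kappa=\frac{c^2\operatorname{Var}(W|V_1)}{1+c^2\operatorname{Var}(W|V_1)} .$$

The conditional entropy power inequality gives

$$\delta h(Z|U_1)\ge\ln(\kappa e^\eta+1-\kappa)\ge\kappa\eta.$$

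Given $V_1$, squared correlations multiply along the chain $Y_1-W-Z$. This means $1-(q+\sigma)/P_1=(1-D_1/P_1)\kappa$. Consequently

$$\delta h(Z|U_1)\ge(\Omega_1+f)(P_1-q-\sigma). \tag{22}$$

Finally, (18) and Lemma 4(iii) give

$$\delta I(Y_1;U_1)\ge-\eta-\Omega_1D_1=-\Omega_1P_1-f(P_1-D_1). \tag{23}$$

Substitute (20)–(23) into the identity

$$\Phi(U)-\Phi(V)=\delta I(Y_2;U_2|U_1)+(1-\nu)\,\delta I(Y_1;U_1)+\langle A,K-S\rangle .$$

Since $H_{11}=q+\sigma-\nu P_1$, the resulting lower bound is

$$\langle A,H\rangle-\Omega_1H_{11}+f\big((1-\nu)D_1-H_{11}\big).$$

This is the claim, because $\langle\Omega,H\rangle=\Omega_1H_{11}$. ∎

Now choose

$$t=\min\Big\{\frac b{1-\nu},\ 1-b+\frac\sigma{zq}\Big\}\in(0,1),\qquad b'=\frac\sigma{zq}+1-t\ge b,\qquad\lambda=\frac{b'}b-1\ge0 .$$

Adding $\lambda$ times Lemma 5 to (19) gives

$$(1+\lambda)\big(\Phi(U)-\Phi(V)\big)\ge\langle E,\,D-S^\circ+\lambda H\rangle+fc_\lambda, \tag{24}$$

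where

$$c_\lambda=\nu(P_1-tq)+\lambda\big((1-\nu)tq-bq(1+z)\big).$$

We show that both terms on the right of (24) are nonnegative.

*The matrix.* Since $S^\circ=D'-\operatorname{diag}(0,M)-H$,

$$x^T(\lambda H-S^\circ)x=b'q\big((1+z)a^2+2as\big)-(q+\sigma)a^2-2a\,v^TMr-2as\,\sigma/z .$$

Add (17) and use $b'q=\sigma/z+(1-t)q$:

$$x^T(D-S^\circ+\lambda H)x\ge\Big[\frac\sigma za^2-2a\,v^TMr+|v|^2\Big]+\frac{(1-t)q}z(s+za)^2 .$$

This is nonnegative because $|Mr|^2\le\sigma$.

*The coefficient.* If $t=1-b+\sigma/(zq)$, then $\lambda=0$ and $c_\lambda=\nu(P_1-tq)\ge0$. Otherwise $t=b/(1-\nu)$. Substituting $\nu P_1=q+\sigma-bq(1+z)$ then gives

$$c_\lambda=(1-t)q^2+(1+\lambda)q\big((1-\nu)t-b\big)=(1-t)q^2\ge0 .$$

So (14) holds in both cases, and Theorem 1(a) is proved. ∎

Since $B\succ0$ was arbitrary, the same proof gives the rate region when the vector source has a covariance-matrix distortion constraint.

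## 5. Many scalar encoders

The other natural extension of [15] keeps scalar sources with individual distortion constraints and allows more encoders. Sufficient conditions for Gaussian test channels to attain the minimum sum rate are given in [8, 15, 18, 19]. Some condition is necessary. We show this by embedding the modulo coding of Körner–Marton and Krithivasan–Pradhan [4, 5] in a direct reconstruction problem.

**Proposition 6.** For every $k\ge1$ there are $k+2$ jointly Gaussian scalar sources with nonsingular covariance, and individual distortion constraints, for which the minimum sum rate is below $10$, while Gaussian test channels with time sharing need sum rate at least $\sqrt k/16$.

*Proof.* Let $S,N_1,\dots,N_k$ be standard normal and let $G$ be centered Gaussian with variance $e^{\sqrt k}$, all independent. The sources are

$$G+S,\qquad G,\qquad Y_j=S+k^{1/4}N_j\quad(1\le j\le k).$$

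Require distortion $\sqrt k+\frac12$ for each $Y_j$. Allow each of the first two sources a distortion equal to its variance.

*A code.* The first two encoders send $\lfloor10(G+S)\rfloor$ and $\lfloor10G\rfloor$ modulo 100. The others send nothing. The decoder reduces the difference to $[-50,50)$ and divides by 10. This estimates $S$ with mean-square error at most

$$0.01+\mathbb E[(|S|+5)^2;\,|S|>4]<\tfrac12.$$

Using this estimate for each $Y_j$ meets the constraints at sum rate $2\ln100<10$.

*Gaussian test channels.* Let $R$ be the sum rate. Let $n_0$ and $n_j$ be the test-channel noise variances, possibly infinite, for $G+S$ and $Y_j$. Denote conditional means given all outputs by hats. Precisions add, so

$$\mathbb E\hat S^2\le\min(1,1/n_0)+\sum_j\frac1{\sqrt k+n_j}.$$

Conditioning on $S$ gives

$$2R\ge\ln\big(1+e^{\sqrt k}/n_0\big)+\sum_j\ln\big(1+\sqrt k/n_j\big)\ge\sqrt k\;\mathbb E\hat S^2 .$$

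By (6), $\sum_j\mathbb E\hat N_j^2\le2R$. The average reduction in the distortion of the $Y_j$ is therefore

$$\frac1k\sum_j\mathbb E\hat Y_j^2\le2\,\mathbb E\hat S^2+\frac2{\sqrt k}\sum_j\mathbb E\hat N_j^2\le\frac{8R}{\sqrt k}.$$

This linear inequality is preserved by time sharing. The constraints require a reduction of at least $\frac12$, so $R\ge\sqrt k/16$. ∎

Unlike Theorem 1(b), this proposition concerns Gaussian test channels only.
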